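# Parameterised Subgraph Counting, modulo Every Integer

Claude

*Autonomous unpublished manuscript*

## Abstract

For a class $\mathcal H$ of graphs and an integer $q\ge 2$, the problem $\#_q\mathrm{Sub}(\mathcal H)$ takes a pattern $H\in\mathcal H$ and a host $G$, and asks for the number of copies of $H$ in $G$, modulo $q$. Curticapean, Dell and Husfeldt conjectured that for $q=2$ the problem is fixed-parameter tractable exactly when $\mathcal H$ is matching splittable. Goldberg and Roth confirmed this for hereditary classes and for classes of trees.

We prove the conjecture for all recursively enumerable classes, by showing that every remaining case is $\oplus\mathrm W[1]$-complete. We also classify the problem for every other modulus. Finally, we show that the almost linear lower bound on the exponent that was derived for hereditary classes does not extend to all classes.

## 1 Introduction

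Which small patterns can be counted efficiently in a large graph? In parameterised complexity theory, one fixes a class $\mathcal H$ of patterns and asks for an algorithm with running time $f(|H|)\cdot|G|^{O(1)}$. If there is one, the problem is *fixed-parameter tractable* (FPT). For exact counting, Curticapean and Marx [4] gave the answer: the problem is solvable in polynomial time if $\mathcal H$ has bounded vertex-cover number, and it is $\#\mathrm W[1]$-hard otherwise. Curticapean, Dell and Marx [3] later explained this result by expanding subgraph counts into homomorphism counts.

### 1.1 Modular Counting

More patterns become tractable modulo $2$. The *matching-split number* $\mathrm{ms}(H)$ is the least number of vertices whose deletion leaves maximum degree at most $1$. A class is *matching splittable* if this number is bounded on it. Curticapean, Dell and Husfeldt [2] showed that patterns from such a class can be counted in polynomial time modulo any fixed power of $2$. Writing $\oplus\mathrm{Sub}$ for $\#_2\mathrm{Sub}$, they proposed a converse.

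**Conjecture** ([2]). *If $\mathcal H$ is not matching splittable, then $\oplus\mathrm{Sub}(\mathcal H)$ is $\oplus\mathrm W[1]$-complete.*

They proved this for paths and for classes of unbounded treewidth. They also proved that counting matchings is hard modulo odd primes, and conjectured the same for all classes of unbounded vertex-cover number. The closest earlier work is that of Goldberg and Roth [7], who established the conjecture modulo $2$ for hereditary classes and for classes of trees.

### 1.2 Our Contributions

We settle both conjectures. In the next two theorems, the algorithms are known [2, 4] and the hardness results are new.

**Theorem 1.** *Let $\mathcal H$ be a recursively enumerable class of graphs. If $\mathcal H$ is matching splittable, then $\oplus\mathrm{Sub}(\mathcal H)$ is solvable in polynomial time. Otherwise it is $\oplus\mathrm W[1]$-complete.*

**Theorem 2.** *Let $\mathcal H$ be a recursively enumerable class of graphs and let $q\ge2$.*

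1. *Suppose that $q$ is a power of $2$. Then $\#_q\mathrm{Sub}(\mathcal H)$ is solvable in polynomial time if $\mathcal H$ is matching splittable. Otherwise it is $\oplus\mathrm W[1]$-hard.*
2. *Suppose that $q$ has an odd prime factor $p$. Then $\#_q\mathrm{Sub}(\mathcal H)$ is solvable in polynomial time if $\mathcal H$ has bounded vertex-cover number. Otherwise it is $\mathrm{Mod}_p\mathrm W[1]$-hard.*

Our reductions are deterministic. We do not use the Exponential Time Hypothesis (ETH), refutations of which have recently been reported (see [8]).

For the hard hereditary classes, Goldberg and Roth also excluded the exponent $o(|V(H)|/\log|V(H)|)$ under the randomised ETH. One might hope to exclude the exponent $o(\mathrm{ms}(H)/\log\mathrm{ms}(H))$ for every hard class. This fails unconditionally.

**Theorem 3.** *For every prime $p$ there is an infinite decidable class $\mathcal H$ with $\mathrm{ms}(H)=\Theta(|V(H)|)$ such that $\#_p\mathrm{Sub}(\mathcal H)$ is solvable in time $f(|H|)\cdot|G|^{O(|V(H)|^{3/4})}$.*

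Our starting point is the fractured-graph method of Peyerimhoff et al. [9], as applied in [7]. One glues vertices of $H$ together to obtain a graph of large treewidth. Hardness follows if a weighted count of the ways to split this graph back into $H$ is non-zero modulo $p$. The difficulty is to control this count for arbitrary $H$, and we use three ideas for it.

- A density argument finds many identical parts of $H$ that are far apart once the vertices of high degree are deleted.
- Splitting a vertex into more than $p$ pieces has weight $0$ modulo $p$. By gluing in spare parts of $H$, we can therefore prescribe the number of pieces at each vertex.
- For long paths, an identity between transpositions shows that one of several gluings has a non-zero count. We do not need to know which.

### Organisation of the Paper

Section 2 reduces hardness to the existence of what we call rigid foldings. Section 3 analyses the structure of the patterns and proves Theorems 1 and 2. Section 4 proves Theorem 3.

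## 2 Preliminaries

Graphs are finite and simple, and classes are closed under isomorphism. We fix a prime $p$, and all congruences are modulo $p$. The neighbours of a vertex set are the vertices outside it that are adjacent to it. A *block* is a bridge or a maximal $2$-connected subgraph.

We use two standard properties of treewidth; see [5] for the protrusion decompositions from which they come.

**Fact 4.** *Let $H$ have $n$ vertices and treewidth at most $w$.*

*(a) For every $M\ge1$, one can delete at most $(w+1)n/M$ vertices so that every remaining component has at most $M$ vertices.*

*(b) For every non-empty $A\subseteq V(H)$ there is a set $Y\supseteq A$ with $|Y|\le2(w+1)|A|$, and there are at most $2|A|$ subsets of $Y$ of size at most $2w+2$, such that the neighbourhood of each component of $H-Y$ lies in one of these subsets.*

For (a), root a tree decomposition and repeatedly delete the bag of a lowest node whose subtree has more than $M$ unprocessed vertices. For (b), mark one node for each vertex of $A$, close the marked set under lowest common ancestors, and take the union of the marked bags.

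### 2.1 Colour-Preserving Homomorphisms and Embeddings

A *$Q$-coloured graph* is a graph with a homomorphism to $Q$. Its vertices and edges are coloured by, or lie *over*, their images. For $Q$-coloured graphs, $\#\mathrm{Hom}$ and $\#\mathrm{Emb}$ count colour-preserving homomorphisms and injective ones, respectively. The graph $Q$ is coloured by the identity. If $J$ has $n_A\ge1$ vertices over each $A\in V(Q)$, put
$$\mu(J)=\prod_{A\in V(Q)}(-1)^{n_A-1}(n_A-1)!\,.$$
The next lemma is an explicit form of the complexity monotonicity principle of [3, 9].

**Lemma 5.** *Let $Q$ have no isolated vertices and let $G$ be $Q$-coloured. In time $f(|Q|)\cdot|G|^{O(1)}$ one can construct a $Q$-coloured graph $G^*$ such that*
$$\#\mathrm{Emb}(J\to G^*)\equiv\mu(J)\cdot\#\mathrm{Hom}(Q\to G)$$
*for every $Q$-coloured graph $J$ with exactly one edge over each edge of $Q$.*

*Proof.* Let $E_A$ be the set of edges of $Q$ at $A$. For each vertex $v$ of $G$ over $A$ and each $I\subseteq E_A$, create one vertex of type $(v,I)$ if $|E_A\setminus I|$ is even, and $p-1$ such vertices otherwise. Join vertices of types $(v,I)$ and $(v',I')$ if $vv'$ is an edge of $G$ whose colour lies in $I\cap I'$.

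For $I_0\subseteq E_A$, the sum $\sum_{I\supseteq I_0}(-1)^{|E_A\setminus I|}$ is $1$ if $I_0=E_A$, and $0$ otherwise. Hence $\#\mathrm{Hom}(J'\to G^*)\equiv\#\mathrm{Hom}(J'\to G)$ if, for all $A$, each vertex of $J'$ over $A$ meets all colours in $E_A$. For all other $J'$ the count is $0$ modulo $p$.

Now expand $\#\mathrm{Emb}(J\to G^*)$ by Möbius inversion over the partitions of $V(J)$ into monochromatic sets. Each edge colour occurs once, so only the coarsest partition survives. Its quotient is $Q$ and its coefficient is $\mu(J)$. ∎

### 2.2 Parameterised Computation

A problem is *$\mathrm{Mod}_p\mathrm W[1]$-hard* if counting $k$-cliques modulo $p$ reduces to it by a parameterised Turing reduction. It is *complete* if there is also a reduction in the other direction. We write $\oplus\mathrm W[1]$ for $\mathrm{Mod}_2\mathrm W[1]$.

For $\#_p\mathrm{Sub}(\mathcal H)$, the latter reduction always exists. Order $V(G)$ and let $k=|V(H)|$. The number of copies of $H$ is the number of increasing homomorphisms $J\to G$, summed over the graphs $J\cong H$ with vertex set $[k]$. Each summand counts the $k$-cliques of a graph on $[k]\times V(G)$.

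**Theorem 6** ([2, 9]). *Let $\mathcal Q$ be a recursively enumerable class of unbounded treewidth. Given $Q\in\mathcal Q$ and a $Q$-coloured graph $G$, computing $\#\mathrm{Hom}(Q\to G)$ modulo $p$ is $\mathrm{Mod}_p\mathrm W[1]$-hard with parameter $|Q|$.*

### 2.3 Foldings and Unfoldings

A *folding* of $H$ is a set of *free* vertices, partitioned into independent sets called *classes*. The other vertices are *pinned*. Let $\widehat Q$ be the simple graph obtained by identifying the vertices in each class, and let $Q$ be its subgraph induced by the classes. We require that $Q$ has no isolated vertices. The *width* of the folding is $\mathrm{tw}(Q)$.

An *unfolding* is a $\widehat Q$-coloured graph $H'$ such that

- $H'\cong H$ as uncoloured graphs,
- every vertex and every edge of $\widehat Q$ occurs as a colour, and
- exactly one vertex lies over each pinned vertex.

We use the same names for the pinned vertices in $H$ and in $H'$, and we call the other vertices of $H'$ free. The *weight* of $H'$ is $\mu(J)$, where $J$ is induced by its free vertices. It is non-zero modulo $p$ exactly when at most $p$ vertices lie over each class.

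An unfolding is *clean* if there is a set $Z$ of pinned vertices such that $H'-Z$ has exactly one edge over each edge of $\widehat Q-Z$, and no isolated free vertex. In that case its only colour-preserving automorphism is the identity.

A folding is *rigid* if all its unfoldings are clean and, up to colour-preserving isomorphism, $H$ itself is the unique unfolding with non-zero weight modulo $p$. We call $\mathcal H$ *foldable* if its members have rigid foldings of unbounded width.

**Lemma 7.** *If $\mathcal H$ is recursively enumerable and foldable, then $\#_p\mathrm{Sub}(\mathcal H)$ is $\mathrm{Mod}_p\mathrm W[1]$-hard.*

*Proof.* Rigidity is decidable, so the graphs $Q$ arising from rigid foldings form a class to which Theorem 6 applies. Given an instance $(Q,G)$, find a corresponding $H$ and folding by search. Construct $\widehat G$ from $G^*$ by adding the pinned vertices and the edges between them. Join a pinned vertex to all vertices over a class whenever it is adjacent to that class in $\widehat Q$.

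By inclusion–exclusion over the colours, the oracle lets us count, modulo $p$, the copies of $H$ in $\widehat G$ that use every vertex colour and every edge colour. As all unfoldings are clean, this number is the sum of $\#\mathrm{Emb}(H'\to\widehat G)$ over the isomorphism types of unfoldings. By Lemma 5, it is congruent to the weight of $H$ times $\#\mathrm{Hom}(Q\to G)$. ∎

Every class of unbounded treewidth is foldable: make each non-isolated vertex a class of its own.

## 3 Classification for Arbitrary Graph Classes

**Outline of Section 3.** Lemma 8 identifies three structures, one of which occurs in every class of bounded treewidth that is not matching splittable. Sections 3.1–3.5 develop the hardness proofs, and Section 3.6 combines them.

A *part* is a graph $F$ with a vertex partition $R\cup\partial\cup S$ such that $F[R]$ is connected and $\partial\cup S=N(R)$ is independent. We put $R^+=F-S$. The *label* of $v\in R$ is $\lambda(v)=N(v)\cap S$. The part is *closed* if $\partial=\emptyset$. A *copy* of $F$ in $H$ is an injection $V(F)\to V(H)$ that maps the neighbourhood of each $v\in R$ onto the neighbourhood of its image. We write $R_i$ and $R_i^+$ for the images under the $i$th copy.

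A part is *abundant* in $\mathcal H$ if, for every $\nu$, there are $H\in\mathcal H$, an integer $D\ge\nu$, and $\nu$ copies that agree on $S$ and satisfy the following conditions. Here $Z$ is the set of vertices of degree greater than $D$, and $L=H-Z$.

- **(A1)** In $H$, the vertices of $S$ have degree greater than $D+\nu$, and those of each $R_i^+$ have degree at most $D-\nu$.
- **(A2)** The graphs $R_i^+$ have pairwise distance greater than $\nu$ in $L$.

A connected subset of $R$, with its neighbours and incident edges, forms another part. This part is abundant if $F$ is.

A *flower of order $k$* consists of $k$ copies of a closed part that agree on $S$ and have disjoint sets $R_i$. We call $S$ its *kernel* and the $R_i$ its *petals*. A closed part that has flowers of unbounded order is abundant: take $D=\nu+|V(F)|$. In a graph of treewidth at most $w$, a flower of order greater than $w$ has a kernel of size at most $w$, since there is no $K_{w+1,w+1}$ minor.

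Finally, let $t:\mathbb N\to\mathbb N$. A part is *$t$-thin* if, for every $a$, deleting at most $a$ vertices from $R^+$ leaves at most $t(a)$ components that avoid $\partial$ and have at most $a$ vertices.

**Lemma 8.** *Suppose that $\mathcal H$ has treewidth at most $w$ and is not matching splittable. Then one of the following holds.*

1. *Some closed part with $|R|\ge3$ is abundant.*
2. *For every $k$, some $H\in\mathcal H$ has $k$ flowers of order $k$ with distinct kernels and with petals of size at most $2$.*
3. *For some $b$ and $t$, there are abundant $t$-thin parts with $|\partial\cup S|\le b$ and with $|R|$ arbitrarily large.*

*Proof.* Suppose that (1) fails and that (2) fails for $k_0>w$. For $H\in\mathcal H$, let $S_0$ be the union of the kernels of all flowers of order $k_0$ with petals of size at most $2$. Then $|S_0|\le wk_0$. Obtain $H^-$ from $H-S_0$ by deleting the components of size at most $2$. Its order $n$ is unbounded, because $\mathrm{ms}(H)\le n+|S_0|$.

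We first show that there is a function $t_0$ with the following property.

> $(*)$ If $|Y|\le a$, then $H^--Y$ has at most $t_0(a)$ components of size at most $a$.

These components have all their neighbours in $Y\cup S_0$, so they form boundedly many flowers of $H$. The flowers with petals of size at least $3$ have bounded order, since (1) fails. The others have order less than $k_0$, since otherwise their petals would have been deleted.

Put $b=2w+2+wk_0$, and fix $m$. Apply Fact 4(a) to $H^-$, and then apply Fact 4(b) to the deleted set, adding a vertex if that set is empty. For $n\ge M$, this gives a set $Y$ of size $O(n/M)$. By $(*)$, the components of $H^--Y$ of size at most $m$ cover $O(m\,t_0(m+b)\,n/M)$ vertices. Fix $M$ large in terms of $m$. Then at least $n/(2M)$ components $R$ satisfy $m<|R|\le M$. Each has at most $b$ neighbours in $H$.

Let $\nu\ge M+b$. Choose $\nu=d_0<d_1<\dots<d_{b+1}$, with each term sufficiently large in terms of the previous one. Then choose $H$ with $n\ge d_{b+1}$. For each $R$, some interval $(d_j,d_{j+1}]$ contains the degree of none of its neighbours. Keep at least $n/(2M(b+1))$ sets $R$ with the same $j$.

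The degrees in $H$ of the vertices of $H^-$ sum to $O(n)$. So the set $A$ of vertices in $V(H^-)\cup S_0$ of degree greater than $d_{j+1}$ has size $O(n/d_{j+1})$. The sets $R$ are disjoint and connected, so Fact 4(b) shows that $N(R)\cap A$ takes $O(n/d_{j+1})$ values. Hence $\Omega(d_{j+1}/M)$ of the sets $R$ share one value $S$.

Put $\partial=N(R)\setminus S$ and $D=d_j+\nu$. Then (A1) holds. Since $L$ has maximum degree at most $D$, each $R^+$ is within distance $\nu$ of at most $(M+b)(D+1)^{\nu+1}$ others. As $d_{j+1}$ is large, we can choose $\nu$ copies of a single part that agree on $S$ and satisfy (A2). By $(*)$, this part is $t$-thin for $t(a)=t_0(a+b)$.

There are only finitely many parts with at most $M+b$ vertices. One of them is therefore obtained for infinitely many $\nu$, and it is abundant. ∎

### 3.1 Many Kernels

**Lemma 9.** *In case (2) of Lemma 8, $\mathcal H$ is foldable.*

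*Proof.* Fix $n\ge3$ and take $k$ large in terms of $n$ and $w$. Call a vertex *low* if its degree is at most $w+1$, and *high* otherwise. Petal vertices are low and kernel vertices are high. Two high vertices are *linked* if they are joined by a path with one or two inner vertices, all low.

By the sunflower lemma, we may assume that the kernels are $S\cup C_i$, where the sets $C_i$ are non-empty and disjoint from each other and from $S$. Pick $z_i\in C_i$. In each petal of flower $i$, consistently name a neighbour $x$ of $z_i$. Let $y$ be the other vertex of the petal, or let $y=x$ if there is none. By the pigeonhole principle, we may assume that the petal size and $N(y)\cap S$ do not depend on $i$.

The number of linked pairs in $\bigcup_i C_i$ is linear in the number of flowers. To see this, choose a linking path for each pair. A low vertex lies on $O_w(1)$ of these paths, so a constant fraction of them are internally disjoint. These form a subdivision of a graph of treewidth at most $w$, and such a graph has linearly many edges. We can therefore keep $n$ flowers such that no vertex of $C_i$ is linked to a vertex of $C_j$ for $i\ne j$.

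For each $j\ne i$, take a separate petal $\{x_{ij},y_{ij}\}$ of flower $i$. Make these petals and the vertices $z_i$ free, and glue $y_{ij}$ to $y_{ji}$. Then $Q$ contains a subdivision of $K_n$. We show that every unfolding $H'$ equals $H$.

No pinned vertex outside $S$ has a smaller degree in $H'$ than in $H$. The vertices of $S$ remain high because of the pinned petals. There are at most $2n^2$ free vertices, so some vertex over $z_i$ is high; call it $z_i$ again. As $H'\cong H$, there are no further high vertices.

The edges of $H$ between low vertices have distinct colours, and each of these colours occurs between low vertices of $H'$. By counting, $H'$ has no further edge between low vertices. In particular, a low vertex over $z_i$ has no low neighbour. Every linked pair of $H$ is linked by a path that avoids the free petals, so it remains linked in $H'$. By counting again, $H'$ has no further linked pair.

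Suppose that the petals have one vertex. Over each glued class there are then a neighbour of $z_i$ and a neighbour of $z_j$. They are distinct, since $z_i$ and $z_j$ are not linked. This accounts for all vertices of $H'$.

Suppose instead that the petals have two vertices. Counting the isolated vertices in the subgraphs induced by the low vertices shows that every free low vertex of $H'$ has a low neighbour. So there is one vertex over $z_i$, one over $x_{ij}$, and at most two over each glued class. The total number of vertices forces exactly two.

In both cases we can identify $V(H')$ with $V(H)$ so that the path from $z_i$ through $x_{ij}$ to $y_{ij}$ is preserved. Then $y_{ij}$ has no neighbour in $C_j$, since that would create a linked pair. Hence $E(H')\subseteq E(H)$, and so $H'=H$. This unfolding is clean with $Z=S$. ∎

### 3.2 Long Bare Paths

A *bare path* of a part is a path in $R$ whose vertices all have degree $2$ in $R^+$. This is the one case in which we do not use a folding. As in the treatment of paths in [2], we use lengths to enforce directions.

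**Lemma 10.** *Let $\mathcal H$ be recursively enumerable. If abundant parts with $|S|\le b$ contain arbitrarily long bare paths, then $\#_p\mathrm{Sub}(\mathcal H)$ is $\mathrm{Mod}_p\mathrm W[1]$-hard.*

*Proof.* Let $\Gamma$ be a connected $4$-regular graph on $[k]$ of large treewidth, and put $c=8k+1$. Take a sufficiently long bare path $u_0,\dots,u_{\ell+1}$. Then take a copy of its part in some $H$, with $\nu>\ell(b+2)$.

By the pigeonhole principle, we can choose edges $e_a^-e_a^+$ for $a\in[c]$, in order along the path, with two properties. First, all $e_a^-$ have the same label, and so do all $e_a^+$. Second, deleting these edges leaves *segments* $s_0,\dots,s_c$ that each have more than $2c$ inner vertices.

For a permutation $\pi$ of $[c]$, obtain $H_\pi$ by replacing each edge $e_a^-e_a^+$ with $e_a^-e_{\pi(a)}^+$. Put $\chi(\pi)=1$ if $H_\pi\cong H$, and $\chi(\pi)=0$ otherwise. Extend $\chi$ linearly to the group ring.

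**A non-zero coefficient.** Follow an Euler tour of $\Gamma$ and hand out the numbers $2,4,\dots,8k$ in order. The first visit to $i$ receives three numbers $a_i-2,\,a_i,\,a_i+2$, and the second visit receives one number $a_i'$. Define the disjoint transpositions
$$I_i=(a_i\ \ a_i'),\qquad J_i=(a_i-2\ \ \ a_i+2).$$
A non-empty product of the $J_i$ preserves all degrees and increases the number of components of $L$. Thus $\chi\big(\prod_i(1+J_i)\big)=1$. Substitute
$$1+J_i=(1+I_i)(1+J_i)-I_i(1+J_i)$$
and expand the product. It follows that, for some $K\subseteq[k]$,
$$\omega:=\sum_{\pi\in\Pi}\chi(\pi)\not\equiv0.$$
Here $\Pi$ consists of the products of those sets of our transpositions that include $I_i$ for every $i\in K$.

**The graph $Q$.** Let $P_\pi$ be the digraph on $[c]$ that has, for $1\le a<c$, an arc $s_a$ from $\pi^{-1}(a)$ to $a+1$. Identify $a_i-2$ with $a_i+2$ for all $i$, and identify $a_i$ with $a_i'$ for all $i\notin K$. For every $\pi\in\Pi$, this gives the same orientation of the same simple graph $Q$. The digraphs $P_\pi$ with $\pi\in\Pi$ correspond exactly to the ways of pairing the incoming and outgoing arcs at each vertex of $Q$.

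Contracting $s_{a_i-2},\dots,s_{a_i+1}$ in $Q$ merges all four numbers of $i$, whether or not $i\in K$. So $\Gamma$ minus an edge is a minor of $Q$.

**The reduction.** Given a $Q$-coloured graph $G$, construct $\widehat G$ from $H-\{u_1,\dots,u_\ell\}$ as follows.

- For each vertex $v$ of $G^*$, add an edge $v^-v^+$ whose ends are labelled like $e_1^-$ and $e_1^+$.
- For each edge $vv'$ of $G^*$ over an arc $s_a$, directed from $v$ to $v'$, add a fresh labelled copy of the segment $s_a$ from $v^+$ to $v'^-$.
- For each $v$ over $1$, add a labelled copy of $s_0$ from $u_0$ to $v^-$. For each $v$ over $c$, add a labelled copy of $s_c$ from $v^+$ to $u_{\ell+1}$.
- Join each new vertex to the vertices in its label.

By inclusion–exclusion, we can count the copies $H'$ of $H$ that contain all old vertices and edges and, for each $a$, an edge of some copy of $s_a$.

Such an $H'$ has $\ell$ new vertices and fewer than $\nu$ new edges. By (A1), its vertices of degree greater than $D$ are exactly those of $Z$. Hence $H'-Z\cong L$. Comparing degree sequences shows that $u_0$, $u_{\ell+1}$ and all new vertices have degree $2$ in $H'-Z$. Each copy of a segment is therefore used entirely or not at all. By the choice of lengths, exactly one copy of each segment is used.

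This leaves $2c$ vertices of the form $v^\pm$. Each of them must carry at least one of the $2c$ remaining segment ends. So each carries exactly one and also uses its edge $v^-v^+$. Counting edges now shows that all available edges to $S$ are used.

Thus the copies $H'$ correspond bijectively to the pairs consisting of some $\pi\in\Pi$ with $\chi(\pi)=1$ and a colour-preserving embedding of $P_\pi$ in $G^*$. By Lemma 5, their number is congruent to $\pm\omega\cdot\#\mathrm{Hom}(Q\to G)$. All choices can be found by search, so Theorem 6 applies. ∎

### 3.3 Gluing Copies of a Part

Let $F$ be an abundant part with $|R|\ge2$, and put $g=|V(F)|$. A *scheme* specifies a folding on $k$ copies of $F$ such that

- all free vertices lie in $R_1\cup\dots\cup R_k$,
- each class contains at most one vertex of each copy, and
- the incidence graph between copies and classes has no cycle of length at most $2g$.

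We apply a scheme to a graph $H$ given by abundance, with $\nu$ large in terms of $k$ and $g$. For a class $A$, let $\Lambda(A)$ be the union of the labels of its members. For an unfolding $H'$, put $L'=H'-Z$. The label of a vertex of $L'$ is its set of neighbours in $Z$.

**Lemma 11.** *Every unfolding $H'$ has the following properties.*

*(a) Its vertices of degree greater than $D$ are those of $Z$, so $L'\cong L$. It is clean with respect to $Z$, and the colouring identifies the edges of $L'$ with those of $L$.*

*(b) $L$ and $L'$ have the same cycles of length at most $g$. In particular, every block of every $R_i^+$ is intact in $L'$.*

*(c) A vertex over a class $A$ has a label contained in $\Lambda(A)$. The total size of the labels of the free vertices is the same as in $H$.*

*Proof.* The graphs $H$ and $H'$ have the same number of edges at free vertices, and this number is less than $\nu$. So (A1) gives the first sentence of (a).

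Gluing creates neither parallel edges nor new cycles of length at most $g$ in $L$. Indeed, such a cycle, or pair of edges, would break into paths in $L$. By (A2), each path has its two ends in the same copy, and hence in different classes. This gives a closed non-backtracking walk of length at most $2g$ in the incidence graph, which is impossible.

It follows that $L$, $L'$ and $\widehat Q-Z$ have equally many edges. So each edge colour occurs once in $L'$, and pinned vertices have the same degrees in $L$ and $L'$. Counting isolated vertices now shows that $H'$ is clean.

Call an edge set *even* if it meets each vertex an even number of times. An even set of at most $g$ edges in $L'$ is even in $\widehat Q-Z$. There it is a union of edge-disjoint short cycles, so it is also even in $L$. As $L'\cong L$, the two graphs have the same even sets of size at most $g$. Cycles are the minimal non-empty even sets, which proves the first sentence of (b). The second follows because any two edges of a block lie on a common cycle.

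Property (c) follows from the colouring and from $|E(H')|=|E(H)|$. ∎

By (c), if $L'=L$ as coloured graphs and the labels are constant on each class, then $H'=H$.

A *tip* is a vertex of $R$ that lies in only one block of $R^+$. Most of our schemes have the following form. Let $\Delta$ be a cubic bipartite graph of girth greater than $g$, properly edge-coloured with $1,2,3$. Such graphs have unbounded treewidth, since large girth forces large clique minors [10]. A *node* consists of copies of $F$ glued along a tree. Its free vertices induce a connected graph, and three of its free tips are designated as *terminals*. Take one node for each vertex of $\Delta$. For each edge of colour $j$, glue together the $j$th terminals of the two nodes. We call this *wiring along $\Delta$*.

Each class meets at most two nodes, and adjacent nodes share a class. A tree decomposition of $Q$ therefore yields one of $\Delta$ with bags at most twice as large. So these schemes have unbounded width.

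### 3.4 Closed Parts and Firm Hairs

Suppose that $\partial\ne\emptyset$. A *hair* is a connected set $X\subseteq R$ with exactly one neighbour in $R^+$, called its *root*. Two hairs that intersect or are adjacent are nested. Otherwise each would contain the root of the other, and their union would be all of $R^+$.

A hair $X$ with root $r$ is *firm* if, for every vertex $u\ne r$, the component of $r$ in $R^+-X-u$ has more than $|X|$ vertices.

In this subsection, $X$ is either the set $R$ of an abundant closed part or a firm hair of an abundant part. We write $X_i$ for its copies and, in the second case, $r_i$ for their roots.

**Lemma 12.** *Fix a scheme whose free vertices lie in $W=X_1\cup\dots\cup X_k$. One can choose $H$ and the copies so that the following holds in every unfolding. The vertices over $W$ split into $k$ pairwise non-adjacent sets, called replicas, each isomorphic to $X$ with its labels. If $X$ is a hair, then adjacency matches the replicas bijectively with the roots, and the isomorphisms extend to the roots.*

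*Proof.* Let $W'$ be the set of vertices over $W$. Then $|W'|=|W|$ and $L'-W'=L-W$. A *candidate* in $L$ or $L'$ is a connected set of $|X|$ vertices that has no neighbour if the part is closed, and exactly one neighbour if $X$ is a hair.

By firmness, no candidate contains any $r_i$. So a candidate either lies inside $W$ or $W'$, or is common to both graphs. The candidates inside $W$ are the $X_i$. Hence there are exactly $k$ candidates inside $W'$.

In the closed case these are components. In the other case, all components of $L$ that meet $W$ have more than $2|X|$ vertices, so the same holds for the components of $L'$ that meet $W'$. Two candidates in $W'$ that intersect or are adjacent would together form a component with at most $2|X|$ vertices. So in both cases the $k$ candidates partition $W'$ and are pairwise non-adjacent. Each root has a neighbour in $W'$, which gives the bijection.

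It remains to control the labels. The *type* of a candidate is its isomorphism class, together with its root and its labels in $Z$. Let $\theta_0$ be the type of $X$, and let $\Theta$ be its orbit under the permutations of $Z$. Let $n(\theta)$ and $n'(\theta)$ count the candidates of type $\theta$ in $L$ and $L'$.

An isomorphism $H'\to H$ permutes $Z$. So $n$ and $n'$ take the same multiset of values on $\Theta$. In particular, the $k$ candidates in $W'$ have types in $\Theta$. Their labels lie in $N(X)\cap S$, and the set $\Theta_0$ of types in $\Theta$ with this property has size at most $|S|!$. Since $n=n'$ outside $\Theta_0$, the two functions take the same multiset of values on $\Theta_0$.

If some candidate in $W'$ has a type other than $\theta_0$, then $n'(\theta_0)<n(\theta_0)$. In that case, replace $H$ with $H'$ and start again with $k$ unused copies. Up to renaming vertices, the replacement changes only edges between $S$ and $W$. So it reduces the margin in (A1) by at most $k|X|$. The value $n(\theta_0)$ decreases within a fixed set of at most $|S|!$ numbers. The process therefore stops after fewer than $|S|!$ replacements, which a large $\nu$ accommodates. ∎

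We need one observation about tips. In the tree of incidences between the vertices and the blocks of a connected graph, the leaves are the non-cut vertices. So a connected graph with at most two non-cut vertices is a path. One with exactly three consists of three paths attached to a common vertex or to the corners of a triangle.

**Lemma 13.** *The class $\mathcal H$ is foldable in each of the following cases.*

*(a) $X$ contains at least three tips.*

*(b) The part is closed and $|X|\ge3$.*

*(c) The part is closed, $|X|=2$, and $p$ is odd.*

*Proof.* For (c), let $X=\{x,y\}$, and take one copy for each edge of $\Delta$. Glue the three copies of $x$ at each vertex on one side of $\Delta$, and the three copies of $y$ at each vertex on the other side. Then $Q=\Delta$. In every unfolding, the free vertices induce a perfect matching, so $L'=L$ and $H'=H$. The weight is $2^{|V(\Delta)|}\not\equiv0$.

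**The scheme.** For (a), a node is one copy of $X$. All its vertices are free, and three tips are the terminals.

For (b), we may now assume that $X$ is a path. Name its ends $x,x'$ so that $|\lambda(x)|\le|\lambda(x')|$, and let $y$ be an inner vertex with a label of maximum size. A node consists of three entirely free copies, with $x_1'$ glued to $y_2$ and $x_2'$ glued to $y_3$. Its terminals are $x_1,x_2,x_3$.

In both cases, wire the nodes along $\Delta$. Let $m(A)\in\{1,2\}$ be the size of a class $A$, and let $\mathrm{tip}(A)\ge m(A)-1$ be its number of tips.

Now we *pad* every class $A$ for which some tip $z$ of $X$ satisfies $\lambda(z)\subseteq\Lambda(A)$. To do so, take $p-m(A)$ further *dummy* copies in which only $z$ is free, and put their vertices $z$ into $A$. This does not change $\Lambda(A)$. Note that every class containing a tip is padded.

**The dummies.** Consider an unfolding of non-zero weight, with $H$ chosen by Lemma 12. Since $z$ is not a cut vertex, the $|X|-1$ pinned vertices of a dummy lie in a single replica. The one remaining vertex of this replica carries all edges of $z$ in $L$, and no other edge of $L'$. Comparing the multisets of labels shows that its label is $\lambda(z)$. So the dummies are unchanged, and we set them aside. At most $m(A)$ vertices remain over each padded class $A$.

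**Counting tips.** By Lemma 11(b), the blocks of the replicas are the original blocks. We claim that at most $\mathrm{tip}(A)$ tips of the remaining replicas lie over a class $A$.

- If $A$ is not padded, then no tip can lie over it, because of the labels.
- If $A$ is padded and $\mathrm{tip}(A)=m(A)$, the claim is immediate.
- If $A$ is padded and $\mathrm{tip}(A)=m(A)-1$, then more than $m(A)$ blocks are shared among at most $m(A)$ vertices. So one of these vertices is not a tip.

The total number of tips is unchanged, so equality holds for every class. Consequently at least $m(A)$ vertices lie over each class $A$. The total number of vertices is also unchanged, so there are exactly $m(A)$.

In case (a), this gives $L'=L$. Each remaining label is contained in the original one, so Lemma 11(c) gives $H'=H$.

In case (b), the first copy in each node is not split at any inner vertex. It is therefore a whole replica, and the other vertex over $\{x_1',y_2\}$ carries both edges of $y_2$. The same argument then applies to the second and third copies, so $L'=L$.

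Each replica has the same multiset of end labels as $X$, and the same multiset of inner labels. The new label of $x$ is contained in $\lambda(x)$, so the choice of $x$ forces both end labels. The new label of $y$ has size at most $|\lambda(y)|$, and every other inner label is contained in the original one. Comparing total sizes forces those other labels, and the multiset then forces the label of $y$. Hence $H'=H$. ∎

### 3.5 Large Parts with Small Hairs

**Lemma 14.** *For every function $t$ and all positive integers $\tau,h,\ell$ there is a number $M(t,\tau,h,\ell)$ with the following property. Let $F$ be an abundant $t$-thin part with $\partial\ne\emptyset$ and with no bare path on $\ell$ vertices. Let $T\supseteq\partial$ be a set of at most $\tau$ vertices of $R^+$ such that every hair avoiding $T$ has at most $h$ vertices. If $|R|>M(t,\tau,h,\ell)$, then $\mathcal H$ is foldable.*

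*Proof.* The *core* is obtained from $R^+$ by deleting all hairs that avoid $T$. The *bush* of a core vertex is the union of the deleted hairs rooted at it. By thinness, a bush has at most $\beta=h\,t(h)$ vertices.

After any one vertex is deleted from the core, every remaining component meets $T$. So the block tree of the core has at most $\tau$ leaves. Call a core vertex *special* if it lies in $T$ or is a cut vertex of the core. For the same reason, each core block has at most $\tau$ special vertices. Put
$$m_0=\tau+2t(\tau+2\beta+2)+2\beta+3.$$

We choose a connected set $C$ of core vertices, three vertices $v_1,v_2,v_3\in C$, and a number $m$.

**Case 1. Some core block has more than $m_0$ vertices.** Delete its special vertices. Each remaining component, together with its bushes, is a component of $R^+$ minus these vertices. By thinness, one of them contains a connected set $C=\{v_1,v_2,v_3\}$ of three vertices of the block. Put $m=2\beta+2$.

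**Case 2. All core blocks have at most $m_0$ vertices.** Put $m=m_0(\beta+1)^2$. If $|R|$ is large, then the core contains a long chain of blocks avoiding $T$. Consecutive blocks share a vertex, called a *joint*, and no other core block meets the inner blocks of the chain.

Any $\ell+1$ consecutive inner blocks contain a tip or a vertex with a non-empty bush, since otherwise their joints form a bare path. Choose three such vertices $v_1,v_2,v_3$, separated from each other and from both ends of the chain by more than $2m$ blocks. Let $C$ be the vertex set of the shortest subchain that contains them.

**The scheme.** A node is one copy of $F$, in which $C$ and its bushes are free. If $v_j$ has an empty bush, then it is a tip, and we make it the $j$th terminal. Otherwise, choose the terminal to be a tip in its bush, and call the component of the bush containing it a *terminal hair*. Wire the nodes along $\Delta$. Labels are constant on classes, so it suffices to prove $L'=L$ for every unfolding.

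A *tuft* of $L$ or $L'$ is a connected set of at most $m$ vertices that has at most one neighbour. It is *near* if it contains a free vertex or a neighbour of one. The tufts that are not near are the same in both graphs. So, for each size and each number of neighbours, $L$ and $L'$ have equally many near tufts.

In both cases above, a core vertex in or next to $C$ stays in a component with more than $m$ vertices when any other vertex is deleted. Hence every near tuft of $L$ lies in a bush. We conclude:

> $(\dagger)$ Every near tuft of $L'$ has a neighbour and has at most $\beta$ vertices.

**Claim 1.** *In $L'$, all core edges at a core vertex end in one vertex, which we call its anchor.*

In Case 1, this follows from Lemma 11(b). In Case 2, suppose that the two core blocks at a free joint $v$ are separated. Consider the two *arms* formed by the $\beta+1$ blocks on either side of $v$. Together they contain at most one $v_j$. A hair meets its root in a single block. So in $L'$ one of the arms contains no terminal and has no terminal hair attached.

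Let $u$ be the vertex of the last block of this arm that lies over its far joint. Let $A$ be the component of $L'-u$ containing the arm's vertex over $v$. Then $A$ lies over the arm and its bushes. As blocks are intact, it has at most one vertex over each of their vertices. So $|A|\le m$, and $A$ is a near tuft. By $(\dagger)$, it is adjacent to $u$. It then contains vertices over $\beta+1$ joints, contradicting $(\dagger)$. This proves Claim 1.

Partition $V(Q)$ into *zones*. For each edge of $\Delta$, of colour $j$, there is a *double zone*. It consists of the two corresponding copies of $v_j$ and their bushes, glued at the terminal. Every other free core vertex forms a *single zone* with its bush.

**Claim 2.** *No vertex of a single zone is split. In each double zone exactly one vertex is split, into two, and this separates the two anchors within the zone.*

Suppose that the number of vertices over a zone exceeds its size by $s$. Since blocks are intact, these vertices induce $s+1$ components, each of size at most $2\beta+2\le m$. By $(\dagger)$, each component contains an anchor. So $s=0$ for a single zone, and $s\le1$ for a double zone. The total excess is $|E(\Delta)|$, which proves Claim 2.

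It remains to show that each double zone is split at its glued terminal. Suppose that some zone is split elsewhere. Then the terminal hair $Y$ on the opposite side is properly contained in a tuft of $L'$. Choose such a zone with $|Y|$ maximum.

A near tuft of $L$ with more than $|Y|$ vertices lies in a component of a bush. By the choice of $Y$, that component is not a terminal hair of a wrongly split zone. By Claim 2, the tuft therefore survives in $L'$. Together with the tuft containing $Y$, this gives $L'$ more near tufts of size greater than $|Y|$ than $L$ has, a contradiction. ∎

### 3.6 The Dichotomy Theorems

**Lemma 15.** *If $\mathcal H$ is recursively enumerable and not matching splittable, then $\#_p\mathrm{Sub}(\mathcal H)$ is $\mathrm{Mod}_p\mathrm W[1]$-hard for every prime $p$.*

*Proof.* By Lemma 7 and the remark following it, we may assume that $\mathcal H$ has bounded treewidth. Cases (1) and (2) of Lemma 8 are covered by Lemmas 13(b) and 9.

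In case (3), Lemmas 10 and 13(b) allow us to assume that the parts have $\partial\ne\emptyset$ and no bare path on $\ell$ vertices, for a fixed $\ell$. By the observation before Lemma 13, there is a number $h$ such that every hair with more than $h$ vertices contains three tips. Put $M_1=M(t,2,h,\ell)$, and choose a part with $|R|>M(t,b+1,M_1,\ell)$.

The hairs containing more than half of the vertices of $R^+$ are nested, so some vertex $z$ lies in all of them. Either Lemma 14 applies with $T=\partial\cup\{z\}$, or there is a hair $X_0$ with
$$M_1<|X_0|\le|V(R^+)|/2.$$
Let $r_0$ be its root. For as long as possible, let $X_{j+1}$ be a largest hair properly contained in $X_j$. Pick a vertex $z'$ in the last of these hairs.

The part defined by $X_0$ is abundant and $t$-thin. Either Lemma 14 applies to it with $T=\{r_0,z'\}$, or some hair $X\subset X_0$ avoids $z'$ and has more than $h$ vertices. Choose such an $X$ that is maximal, and let $r$ be its root. By Lemma 13(a), it suffices to show that $X$ is firm.

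Let $j$ be the last index with $X\subset X_j$. Then $X_{j+1}$ is disjoint from $X\cup\{r\}$, and $|X_{j+1}|\ge|X|$. So both $X_{j+1}\cup\{r\}$ and $R^+-X_0$ have more than $|X|$ vertices. Let $u\ne r$, and let $A$ be the component of $r$ in $R^+-X-u$. We check that $A$ contains one of these two sets.

- If $u\in X$, then $A=R^+-X$.
- If $u\notin X_0$, then $A\cup X$ contains the connected set $X_0$. So $A\supseteq X_{j+1}\cup\{r\}$.
- If $u\in X_0\setminus X$ and $r_0\in A$, then $A$ contains the connected graph $R^+-X_0$.
- Otherwise, $A\cup X$ is a hair inside $X_0$ that properly contains $X$. By maximality it contains $z'$, and hence $X_{j+1}$. So again $A\supseteq X_{j+1}\cup\{r\}$. ∎

*Proof of Theorems 1 and 2.* The algorithms are given in [2, 4], and membership in $\oplus\mathrm W[1]$ was shown in Section 2.2. A count modulo $q$ determines the count modulo each prime factor of $q$. So Lemma 15 covers all classes that are not matching splittable.

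It remains to consider an odd prime $p$ and a matching-splittable class of unbounded vertex-cover number. Deleting boundedly many vertices from its members leaves unboundedly many components that are single edges. By the pigeonhole principle, some closed part with $|R|=2$ has flowers of unbounded order, and is therefore abundant. Lemmas 13(c) and 7 give hardness. ∎

## 4 A Hard Class with a Sublinear Exponent

The following construction relies on a version modulo $p$ of the congruence between the permanent and the determinant modulo $2$; compare Glynn [6].

*Proof of Theorem 3.* Let $d\ge2$ and $r=2^d$. Let $S$ be the union of disjoint sets $S_1,\dots,S_r$ of size $d$. A *type* is a three-vertex path whose vertices are coloured with subsets of $S$, taken up to reflection. Let $\mathcal D$ consist of the types whose three colours are contained in a common $S_j$. Then $|\mathcal D|=\Theta(r^4)$.

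To construct $H_d$, put on $S$ the lexicographically first graph with no non-trivial automorphism. Add $p-1$ disjoint paths of each type in $\mathcal D$, and join each vertex of colour $A$ to $S\setminus A$. Both $|V(H_d)|$ and $\mathrm{ms}(H_d)$ are $\Theta(r^4)$.

The vertices of $S$ are exactly those of degree greater than $|S|+2$. So a copy of $H_d$ in $G$ determines a unique embedding $\iota$ of $H_d[S]$. Enumerate the at most $|G|^{rd}$ choices of $\iota$. For each choice, colour every vertex $v$ of $G-\iota(S)$ with the set of all $s\in S$ such that $\iota(s)$ is not adjacent to $v$.

A copy extending $\iota$ is specified by two choices. The first is a set $\mathcal P$ of $(p-1)|\mathcal D|$ disjoint three-vertex paths. The second is an enlargement of their colours after which every type in $\mathcal D$ occurs $p-1$ times.

For a type $\theta$, define the linear form
$$\ell_\theta=\sum_{\eta\in\mathcal D}a(\theta,\eta)\,x_\eta,$$
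where $a(\theta,\eta)$ counts the ways to enlarge the colours of a path of type $\theta$ so that it has type $\eta$. The number of second choices is the coefficient of $\prod_{\eta\in\mathcal D} x_\eta^{p-1}$ in $\prod_{P\in\mathcal P}\ell_{\mathrm{type}(P)}$.

We have $\ell_\theta=0$ for $\theta\notin\mathcal D$. Moreover, $\ell_\theta^{\,p}$ is congruent to a linear combination of the powers $x_\eta^p$. So the coefficient vanishes modulo $p$ unless every type in $\mathcal D$ already occurs exactly $p-1$ times in $\mathcal P$. In that case the coefficient is $1$, since any proper enlargement increases the total size of the colours.

It therefore suffices to count the colour-preserving copies of $H_d-S$ in $G-\iota(S)$, and we can do this exactly. Expand the number of embeddings into homomorphism counts from quotients by monochromatic partitions, and divide by the number of colour-preserving automorphisms.

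Each quotient has $O(r^3)$ vertices of colour $\emptyset$. After these are deleted, each component uses only subsets of a single $S_j$ as colours, and so has $O(r^3)$ vertices. All quotients thus have treewidth $O(r^3)$. Dynamic programming gives the running time $f(|H_d|)\cdot|G|^{O(r^3)}$, and $r^3=\Theta(|V(H_d)|^{3/4})$. ∎

## 5 Conclusion and Open Questions

Theorems 1 and 2 classify $\#_q\mathrm{Sub}(\mathcal H)$ for every modulus and every recursively enumerable pattern class. The criterion is the matching-split number when $q$ is a power of $2$, and the vertex-cover number otherwise.

The optimal exponent for an individual pattern remains open. Our proof gives no useful estimate of how fast the treewidth of $Q$ grows with $\mathrm{ms}(H)$, while Theorem 3 shows that the exponent can be $O(\mathrm{ms}(H)^{3/4})$. Can counting $H$ modulo $2$ always simulate a coloured homomorphism problem of treewidth $\mathrm{ms}(H)^{\Omega(1)}$?
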